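\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
{\theoremstyle{definition}\newtheorem{defi}{Definition}[section]}
{\theoremstyle{plain}\newtheorem{thm}[defi]{Theorem}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}}
{\theoremstyle{remark}\newtheorem{rmq}[defi]{Remark}}
\def\T{\mathbb T}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\N{\mathbb N}
\def\cH{\mathcal H}\def\cC{\mathcal C}\def\eps{\epsilon}\def\tm{\tilde m}
\def\sv{\mathfrak s}\def\la{\langle}\def\ra{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cn}{cn}

\title{Smooth invariant measures and almost periodic dynamics of the cubic Klein-Gordon equation on $\T^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
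For every real value of the squared mass, zero included, we construct invariant probability measures on $C^\infty(\T^3)\times C^\infty(\T^3)$ for the cubic Klein-Gordon equation. The law of the Hamiltonian can be any prescribed density on $(0,\infty)$. The measures vanish on all sets of finite Hausdorff dimension, and almost every solution is almost periodic in every Sobolev space without being quasi-periodic. The proof produces infinite-dimensional invariant tori on almost every positive energy level, in three space dimensions and with no external parameter.
\end{abstract}
\paragraph{Classification:} 28D05, 35B15, 35L71, 37K55, 37L40.
\tableofcontents

\section{Introduction}
We study the real solutions of the Klein-Gordon (KG) equation
\begin{equation}\label{KG}
\partial_t^2u-\Delta u+mu+u^3=0,\qquad (t,x)\in\R\times\T^3,\quad \T=\R/2\pi\Z,
\end{equation}
where the squared mass $m=m_0^2$ is a fixed real number. The Hamiltonian is
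\[
E(y)=\int_{\T^3}\Big(\tfrac12|\partial_tu|^2+\tfrac12|\nabla u|^2+\tfrac m2u^2+\tfrac14u^4\Big)dx,\qquad y=[u,\partial_tu].
\]
Write $\cH^{s,s-1}=H^s\times H^{s-1}$, with its usual norm $\|\cdot\|_{s,s-1}$, and $\cH^\infty=C^\infty\times C^\infty$. The equation has a continuous global flow $\phi_t$ on $\cH^{1,0}$. We ask how regular and how non-degenerate a $\phi_t$-invariant measure can be. The two requirements have to be taken together, since the solutions independent of $x$ already carry smooth invariant measures, of dimension at most two.

\subsection{Invariant measures and invariant tori: earlier approaches}
\paragraph{Gibbs measures.} Bringmann, Deng, Nahmod and Yue \cite{BDNY} proved the invariance of the Gibbs measure for the renormalized cubic equation on $\T^3$. That measure lives on distributions of negative order and gives no mass to the energy space.

\paragraph{Fluctuation-dissipation measures.} Extending the method of \cite{K,KS}, Sy \cite[Theorem 1.1]{Sy} obtained an invariant measure concentrated on $\cH^{2,1}$, with a finite second moment in that norm, an exponential moment of $E$, and a density for the law of $E$. His theorem concerns $\T^3$ with $m>0$, and smooth bounded domains. For equations having further conservation laws, related methods give higher regularity \cite{Sy2} or measures vanishing on finite-dimensional sets \cite{FS}. We know of no such result for \eqref{KG}.

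\paragraph{Invariant tori.} An invariant torus carries an invariant measure. Finite-dimensional tori of small amplitude for wave equations are constructed in \cite{P96} in one dimension, and in \cite{B05,BB,W} in higher dimension under various non-degeneracy hypotheses. Infinite-dimensional tori were first obtained with infinitely many external parameters \cite{B96,P02}; see \cite{CLW} for KG on the circle. Bernier, Gr\'ebert and Robert \cite{BGR} removed the parameters for the Schr\"odinger equation. Their work was followed by full-dimensional tori for that equation \cite{BP}, and by results for perturbed mKdV and Benjamin--Ono equations \cite{WY,H}. These four papers are set on the circle. In higher dimension, the Euler equation has explicit examples \cite{FM}.

\subsection{The main result and comments}
\begin{thm}\label{main}
Let $m\in\R$, and let $\nu$ be any probability measure on $(0,\infty)$ with a density. There is an invariant probability measure $\mu$ for \eqref{KG} on $\cH^{1,0}$ such that:
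\begin{itemize}
\item $\mu(\cH^\infty)=1$, and for every $s\ge1$ there is $C_s$ with
\begin{equation}\label{bound}
\|y\|_{s,s-1}^2\le C_s(1+E(y))\qquad\mu\text{-almost surely};
\end{equation}
\item the law of $E$ under $\mu$ is $\nu$;
\item every subset of $\cH^{1,0}$ of finite Hausdorff dimension is $\mu$-null;
\item $\mu$-almost no $y$ is invariant under a nonzero translation of $\T^3$;
\item $\mu=\int\mu_e\,\nu(de)$, where $\mu_e$ is the Haar measure of an invariant torus in $\cH^\infty\cap\{E=e\}$ homeomorphic to $\T^\N$. On this torus the flow is a translation with rationally independent frequencies, so $\mu_e$ is ergodic.
\end{itemize}
\end{thm}

\begin{rmq}
If $\nu$ is the exponential law, \eqref{bound} gives Gaussian tails in every Sobolev norm. Thus Theorem \ref{main} contains all the conclusions of \cite[Theorem 1.1]{Sy} on the torus. It also covers $m\le0$, hence the wave equation on $\T^3$.
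\end{rmq}

\begin{cor}\label{cor}
For $\mu$-almost every $y$ and every $s\ge 1$, the orbit $t\mapsto\phi_ty$ is almost periodic in $\cH^{s,s-1}$, and in particular bounded and recurrent there. It is not quasi-periodic.
\end{cor}

To our knowledge, no infinite-dimensional torus depending on more than one space variable was known for a non-integrable wave or Schr\"odinger equation without external parameters. The theorem has two limitations. It does not improve the bounded domain part of \cite{Sy}, because the proof uses translation invariance. Also, our tori lie close to spatially constant solutions (of arbitrary amplitude), so $\mu$ does not have full support.

We add one frequency at a time, which is P\"oschel's scheme \cite{P02}, used with internal parameters in \cite{BGR}. Each new wave has a very large wave vector, so it sees the previous solution only through the effective mass $m+3\la u^2\ra$. This reduces the twist condition to a scalar recursion. A high mode is used to compute the twist in \cite{H} as well. The small divisors are treated by Bourgain's multiscale method. The separation of chains comes from \cite{B95} and \cite[Ch.~20]{B05}, the use of Cartan's estimate from \cite{BGS}, and the elimination of resonances along steep curves from \cite{B05}. We prove the versions that we need. The particular difficulty here is that a wave of tiny amplitude confines the frequency vector to a neighbourhood of a hypersurface. Lemma \ref{transv} shows that this hypersurface is transversal to every resonance near the light cone, and no other resonance matters.

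\paragraph{Notation.} On $\Z^n$ we use the supremum norm, and $\Lambda_M=\{|\ell|\le M\}$. On $\Z^3$, seen as the set of spatial frequencies, the norm is Euclidean. The $\ell^p$ norms are written $|\cdot|_p$. For $f$ on $\T^n$, $\la f\ra$ is its mean, and $X_\rho$ ($1\le\rho\le2$) is the Hilbert space with norm
\[
\|f\|_\rho^2=\sum_\ell|\hat f(\ell)|^2e^{2\rho|\ell|^{1/2}}.
\]
It satisfies $\|fg\|_\rho\le C\|f\|_\rho\|g\|_\rho$, because
\begin{equation}\label{concave}
|\ell+\ell'|^{1/2}\le|\ell|^{1/2}+|\ell'|^{1/2}-\tfrac12\min(|\ell|,|\ell'|)^{1/2}.
\end{equation}
We call $f$ \emph{symmetric} if $\hat f(-\ell)=\hat f(\ell)$, and $\hat f(\ell)=0$ whenever $\sum\ell_i$ is even. The letter $\Gamma$ denotes a function $\Gamma(r)=\exp(C\log^C(3+r))$, where $C$ may change at each occurrence.

Given $k_1,\dots,k_n\in\Z^3$ and $\omega\in\R^n$, put
\[
K\ell=\sum\ell_ik_i,\qquad p(\ell)=(\omega\cdot\ell,K\ell),\qquad Q(\sigma,k)=|k|^2-\sigma^2.
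\]
If $Q(p)$ denotes the multiplier with symbol $Q(p(\ell))$, then $u=U(\theta+\omega t+K^Tx)$ solves \eqref{KG} whenever $(Q(p)+m)U+U^3=0$.

\section{Invariant tori and their ergodic consequences}
\begin{defi}
A \emph{KG torus} is a continuous map $\Psi:\T^\N\to\cH^\infty$ with continuous partial derivatives $\partial_j\Psi$, together with a rationally independent sequence $\omega$, such that
\[
\phi_t\Psi(\theta)=\Psi(\theta+\omega t),\qquad \int\Psi(\theta)e^{-i\theta_j}d\theta\ne0\quad\text{for all }j.
\]
\end{defi}

\begin{prop}\label{erg}
A KG torus is injective, and the vectors $\partial_j\Psi(\theta)$ are linearly independent at each $\theta$. The image of the Haar measure is invariant and ergodic, and $E\circ\Psi$ is constant. Each orbit is almost periodic in every $\cH^{s,s-1}$ and is not quasi-periodic.
\end{prop}
\begin{proof}
By Kronecker's theorem the translation flow is minimal and uniquely ergodic. If $\Psi(\theta+v)=\Psi(\theta)$ at one point, this persists along the orbit, hence holds everywhere. The coefficient of $e^{i\theta_j}$ then gives $v_j=0$ in $\T$. Likewise, a finite sum $\sum v_j\partial_j\Psi$ solves the linearized equation along each orbit. If it vanishes at one point it vanishes everywhere, so $v=0$. Finally, an orbit has a nonzero Bohr coefficient at every $\omega_j$, so its frequencies span a space of infinite dimension over $\mathbb Q$.
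\end{proof}

\section{Multiscale control of the linearized KG operator}\label{secMS}
Fix $n$, $K$ and \emph{data} $(\omega,V)$, where $V$ is real and even and $|\omega|+\|V\|_1\le C_0$. In this section, constants and the meaning of ``large'' depend only on $n,K,C_0$. For $\xi=(\sigma,k)\in\R\times\Z^3$ define
\[
(H_\xi\psi)(\ell)=Q(\xi+p(\ell))\psi(\ell)+(\hat V*\psi)(\ell),\qquad \ell\in\Z^n.
\]
We use the following exponents, with $\eps_0=1$, and drop the index $n$ when it is clear:
\[
\tau_n=40n,\qquad A_n=300n+100,\qquad \alpha_n=\frac1{20A_n^5},\qquad \eps_n=\frac{\alpha_n\eps_{n-1}}{30n}.
\]

\subsection{Definitions and a-priori estimates}
Let $\sv_M(\xi)$ be the minimum of $|H_\xi\psi|_2$ over unit vectors supported in $\Lambda_M$. Its square is the lowest eigenvalue of $P_M=1_{\Lambda_M}H_\xi^2 1_{\Lambda_M}$, a monic matrix polynomial of degree $4$ in $\sigma$. Put $\eta_M=e^{-M^\alpha}$.

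\begin{defi}
The point $\xi$ is \emph{$M$-resonant} if $\sv_M(\xi)\le\eta_M$. It is \emph{$M$-good} if some real $g$ supported in $\Lambda_M$ satisfies
\[
|g|_1\le e^{M^{1/4}},\qquad|H_\xi g-\delta_0|_1\le e^{-M^\eps}.
\]
It is \emph{$M$-regular} if this holds with $1/2$ as the last bound. When $\xi$ is fixed, these words are applied to a site $\ell$ if they apply to $\xi+p(\ell)$. The data have property $(\mathrm P_M)$ if
\begin{enumerate}
\item[(i)] every $\xi$ which is not $M$-resonant is $M$-good;
\item[(ii)] for every $k$, the set $\{\sigma:\sv_M(\sigma,k)\le3\eta_M\}$ has measure at most $e^{-M^\eps}$.
\end{enumerate}
\end{defi}

Since $\hat V*$ is bounded,
\begin{equation}\label{sing}
\sv_M(\xi)\le3\ \Longrightarrow\ |Q(\xi+p(\ell))|\le C\text{ for some }\ell\in\Lambda_M\ \Longrightarrow\ \big||\sigma|-|k|\big|\le CM.
\end{equation}
At an $M$-regular site $\ell$, the translate of $g$ gives
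\begin{equation}\label{repr}
\psi(\ell)=(g,H_\xi\psi)-(H_\xi g-\delta_\ell,\psi).
\end{equation}
Hence, if $\supp\psi$ is finite and consists of $M$-regular sites,
\begin{equation}\label{apriori}
|\psi|_\infty\le2e^{M^{1/4}}|H_\xi\psi|_\infty.
\end{equation}
Let $\partial_B\Lambda$ be the set of sites within distance $B$ of both $\Lambda$ and its complement.

\begin{lem}\label{cut}
Let $B\ge M^2$ be large and $|\psi|_\infty\le1$. Suppose that $|H_\xi\psi|\le\eta$ on $\partial_{3B}\Lambda$ and that all sites of $\partial_{2B}\Lambda\cap\supp\psi$ are $M$-regular. Then
\[
|[H_\xi,1_\Lambda]\psi|_1\le C\big(e^{M^{1/4}}\eta+e^{-B^{1/5}}\big)\min(\#\Lambda,\#\supp\psi).
\]
\end{lem}
\begin{proof}
By \eqref{repr} and the decay of $\hat V$, for $\ell\in\partial_{2B}\Lambda$ we have
\[
|\psi(\ell)|\le e^{M^{1/4}}\eta+\tfrac12\sup_{|\ell'-\ell|\le2\sqrt B}|\psi(\ell')|+Ce^{B^{1/8}-B^{1/4}/2}.
\]
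Iterating $\lfloor\sqrt B/2\rfloor$ times gives $|\psi|\le2e^{M^{1/4}}\eta+e^{-B^{1/5}}$ on $\partial_B\Lambda$. The commutator is bounded by $\sum|\hat V(\ell-\ell')||\psi(\ell')|$, over the pairs with exactly one point in $\Lambda$. For such a pair, either $\ell'\in\partial_B\Lambda$ or $|\ell-\ell'|>B$.
\end{proof}

\subsection{Passing to a larger scale}
For large $N$ put
\begin{equation}\label{scale}
M=M(N)=\lceil(\log N)^{2/\eps}\rceil,\qquad M'=\lceil(4M)^{1/\eps}\rceil.
\end{equation}
Write $Q(\cdot,\cdot)$ for the bilinear form of $Q$. We consider two conditions on the data.
\begin{itemize}
\item[$(\mathrm D_N)$] Let $Y\in[N^\eps,N^2]$ be an integer. If $\ell_1,\dots,\ell_d\in\Lambda_Y$ are linearly independent, $d\le4$, and $(K\ell_i)$ has rank at least $d-1$, then $|\det Q(p(\ell_i),p(\ell_j))|\ge Y^{-\tau}$.
\item[$(\mathrm R_N)$] If $N^{20\eps}\le|\ell|\le2N$, then $p(\ell)$ is not $M$-resonant. Neither is $\xi+p(\ell)$, for any $M$-resonant $\xi$ with $|\xi|\le N^{12\eps}$.
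\end{itemize}

\begin{lem}\label{chain}
Assume $(\mathrm P_M)$ and $(\mathrm D_N)$, and let $B=\lfloor N^{10\alpha}\rfloor$. For any $\xi$, a sequence of distinct $M$-resonant sites $\ell_i\in\Lambda_N$ with $|\ell_{i+1}-\ell_i|\le B$ has fewer than $\sqrt N$ terms.
\end{lem}
\begin{proof}
For fixed $k$, the boundary of the set of resonant $\sigma$ consists of zeros of $\det(P_M-\eta_M^2)$. So this set has at most $CM^n$ components, each of length at most $e^{-(\log N)^2}$. By $(\mathrm D_N)$ with $d=1$, we have $|\omega\cdot\ell|\ge(2N)^{-\tau}$ if $0<|\ell|\le2N$ and $K\ell=0$. Therefore each value of $K\ell_i$ occurs at most $CM^n$ times.

By \eqref{sing}, choose $\ell_i'$ within distance $M$ of $\ell_i$ so that $x_i=\xi+p(\ell_i')$ satisfies $|Q(x_i)|\le C$. Each value of $K\ell'_i$ occurs at most $CM^{n+3}\le B$ times.

Put $J_d=B^{A^d}$ and suppose that there are at least $J_5$ terms; note that $J_5\le\sqrt N$. For an interval $I$ of indices, let $W_I\subset\R^4$ be the span of the $x_i-x_{i'}$, $i,i'\in I$. The minimum of $\dim W_I$ over $\#I=J_d$ is nondecreasing in $d\in\{0,\dots,5\}$. Hence it has the same value for some $d$ and $d+1$. Take a minimizing $I$ with $\#I=J_{d+1}$. All its subintervals with $J_d$ elements span the same space $W=W_I$.

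Let $Y=3BJ_d$. For each $i\in I$, the space $W$ has a basis of vectors $x_{i'}-x_i=p(\ell'_{i'}-\ell'_i)$ with $|\ell'_{i'}-\ell'_i|\le Y$. Expanding $Q(x_{i'})$ gives $|Q(x_i,x_{i'}-x_i)|\le CY^2$. By $(\mathrm D_N)$, $Q$ is nondegenerate on $W$, and Cramer's rule bounds the $Q$-orthogonal projection of $x_i$ on $W$ by $CY^{\tau+9}$. The differences of the $x_i$, $i\in I$, belong to $W$, so they obey the same bound. Counting the values of $K\ell_i'$ gives
\[
J_{d+1}\le CBY^{3\tau+27}\le CJ_d^{6\tau+55}<J_d^A,
\]
a contradiction.
\end{proof}

We use Cartan's estimate \cite[Ch.~I, Theorem 11]{L} in the following form. Let $f$ be holomorphic on a disc of radius $d$ and centre $w$, with $f(w)\neq0$ and $|f|\le e^{t_0}|f(w)|$, and let $t\ge1$. On the concentric disc of radius $d/6$ one has $|f|\ge e^{-Ctt_0}|f(w)|$, outside discs whose radii sum to at most $de^{-t}$.

\begin{prop}\label{step}
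For large $N$, the properties $(\mathrm P_M)$, $(\mathrm P_{M'})$, $(\mathrm D_N)$ and $(\mathrm R_N)$ imply $(\mathrm P_N)$.
\end{prop}
\begin{proof}
\textbf{Step 1: Property (i).} Let $\xi$ not be $N$-resonant. Then $h=H_\xi P_N^{-1}\delta_0$ satisfies $|h|_2\le e^{N^\alpha}$, and $H_\xi h=\delta_0$ on $\Lambda_N$. Take $B$ as in Lemma \ref{chain}. Consider $0$ and all the sites that can be reached from it by steps of length at most $B$ through $M$-resonant sites. Let $\Lambda$ be the $B/2$-neighbourhood of this set. By that lemma $\Lambda\subset\Lambda_{N/2}$. The set $\partial_{3B/8}\Lambda$ contains neither $0$ nor an $M$-resonant site. Lemma \ref{cut}, with $B/8$ and $\eta=0$, shows that $g=1_\Lambda h$ satisfies
\[
|H_\xi g-\delta_0|_1\le CN^ne^{N^\alpha-(B/8)^{1/5}}\le e^{-N^\eps},\qquad|g|_1\le CN^ne^{N^\alpha}\le e^{N^{1/4}}.
\]

For (ii), fix $k$ and call a site \emph{low} if $|\sigma+\omega\cdot\ell|\le N^{11\eps}$.

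\textbf{Step 2: Values of $\sigma$ with no low $M$-resonant site in $\Lambda_N$.} Let $\psi$ be a unit vector supported in $\Lambda_N$ with $|H_\xi\psi|_2\le3\eta_N$. Apply Lemma \ref{cut} with $B=N^{10\eps}$ to the half-space $\{\sigma+\omega\cdot\ell\ge0\}$. This half-space cuts $\Lambda_N$ into two parts. For one of them, say $\Lambda'$, the matrix $1_{\Lambda'}H_\xi1_{\Lambda'}$ has an eigenvalue of modulus at most $\eta=CN^ne^{-N^{2\eps}}$.

There are $O(N^n)$ possible sets $\Lambda'$. Fix one, and a half-line of $\sigma$ on which all the $\sigma+\omega\cdot\ell$, $\ell\in\Lambda'$, have the same sign. Moving outward by $t$ lowers every ordered eigenvalue by at least $t^2$. So the values of $\sigma$ in question have total measure at most $CN^{2n}\sqrt\eta$.

\textbf{Step 3: The other values.} Suppose that $\Lambda_N$ contains a low $M$-resonant site at $\sigma=\sigma_0$. Then $|\sigma_0|+|k|\le CN$. By \eqref{sing} and $(\mathrm R_N)$, $\Lambda_N$ contains at most $R=(3N^{20\eps})^n$ resonant sites. By \eqref{apriori} and the min-max principle, $P_N(\sigma_0)$ has at most $R$ eigenvalues below $e^{-2M}$. Let $\Pi$ be the corresponding spectral projection.

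For complex $\sigma$ with $|\sigma-\sigma_0|\le d:=e^{-3M}$, the matrix $S=(P_N(\sigma)+\Pi)^{-1}$ has norm at most $2e^{2M}$. Let $F=I-\Pi S\Pi$ on the range of $\Pi$, and $f=\det F$. Then $|f|\le e^{3MR}$ and
\[
F^{-1}=I+\Pi P_N^{-1}\Pi,\qquad P_N^{-1}=S+S\Pi F^{-1}\Pi S.
\]
By $(\mathrm P_{M'})$, the $\sigma$ for which $\Lambda_N$ contains an $M'$-resonant site have measure at most $CN^ne^{-4M}$. Hence \eqref{apriori} gives a real $\sigma_1$ with $|\sigma_1-\sigma_0|\le d/100$ and $\|P_N(\sigma_1)^{-1}\|\le e^{2M'}$. Thus $|f(\sigma_1)|\ge e^{-3M'R}$.

Apply Cartan's estimate on the disc of radius $d/2$ about $\sigma_1$, with $t=2N^\eps$, and then Cramer's rule. For real $|\sigma-\sigma_0|\le d/100$, outside a set of measure $de^{-2N^\eps}$,
\[
\|P_N^{-1}\|\le\exp(CN^\eps M'R)<(3\eta_N)^{-2},
\]
because $(20n+2)\eps<\alpha$. The values $\sigma_0$ are covered by $CN/d$ such intervals. The measures found in Steps 2 and 3 add up to less than $e^{-N^\eps}$.
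\end{proof}

\section{Dependence on parameters and removal of resonances}
\begin{defi}
Let $(\cC_r)_{r\ge r_0}$ be a decreasing sequence of compact sets in a real Euclidean space. A \emph{tower} over it is a sequence of uniformly bounded holomorphic maps $f_r$, defined on the complex $1/\Gamma(r)$-neighbourhood of $\cC_r$ and real at real points, with $\|f_{r+1}-f_r\|\le Ce^{-cr}$ on the domain of $f_{r+1}$.
\end{defi}
By Cauchy's estimates, the derivatives of any fixed order satisfy bounds of the same kind on the neighbourhoods of half the size. Their limits on $\cC_\infty=\bigcap\cC_r$ are called the derivatives of $f=f_\infty=\lim f_r$. The limit is Lipschitz and satisfies Taylor's formula of order one with a quadratic remainder. To see this, estimate $f_{r+1}-f_r$ by its derivatives for two close points and by its size for two distant points, and sum over $r$.

\begin{lem}\label{elim}
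Let $I$ be a cube of side at most $1$. Let $\omega(\zeta)$ and $V(\zeta)\in X_1$ be data that are $C_0$-Lipschitz on $I$, and holomorphic and bounded by $C_0$ on the concentric polydisc whose radius is four times the side. Let $M$ be large, $S\ge M^2$ and $B\ge1$. Let $\mathcal Z$ be a finite set of pairs $(s,k')$, where $k'\in\Z^3$ and $s\in C^1(I)$ satisfies $|\partial_is|\ge3S$ on $I$ for some $i$.

The following holds for $\zeta\in I$ outside a set of measure
\[
M^C\big(S^{-1}+B^3e^{-M^\eps}\#\mathcal Z\big).
\]
Let $(s,k')\in\mathcal Z$. Let $\omega^*,V^*,s^*$ be at distance less than $e^{-\sqrt M}$ from $\omega(\zeta),V(\zeta),s(\zeta)$, and let $(\omega^*,V^*)$ satisfy $(\mathrm P_M)$. Then, for the starred data, $(s^*,k')$ is not $M$-resonant, and neither is $\xi+(s^*,k')$ for any $M$-resonant $\xi$ with $|\xi|\le B$.
\end{lem}
\begin{proof}
The set where the conclusion fails for a given pair is open. By Fubini's theorem we may fix $i$ and work on a segment parallel to the $i$th axis, with coordinate $t$. We claim that for each $k$ there are at most $M^C$ functions $\varphi(t)$, each $S$-Lipschitz, with the following property. For $t$ outside a set of measure $M^C/S$, independent of $k$, every point $(\sigma,k)$ that is resonant for some starred data satisfies $|\sigma-\varphi(t)|\le e^{-M^\eps}$ for one of the $\varphi$.

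Suppose first that $|k|\ge C_1M$, with $C_1$ large. By \eqref{sing}, $|\sigma|\ge|k|/2$. On each of these two half-lines, each ordered eigenvalue of $1_{\Lambda_M}H_\xi1_{\Lambda_M}$ is monotone, with slope at least $2$ in modulus, and has one zero. A change $(\Delta\omega,\Delta V)$ of the data is dominated, in the order of symmetric matrices, by a shift of $\sigma$ of size $CM|\Delta\omega|+C\|\Delta V\|_1$. So the zeros move by at most this amount, and they are the required functions. No $t$ is excluded.

There remain $O(M^3)$ values of $k$, for which $|\sigma|\le CM$. Replace $\omega$ and $V$ by their Taylor polynomials of degree $M$ in $t$. The resulting $\sv_M$ differs from the starred one by $O(M^2e^{-\sqrt M})=o(\eta_M)$. If $\sigma$ is resonant for the starred data, $(\mathrm P_M)$ provides $\sigma'$ within $e^{-M^\eps}$ of it at which the starred $\sv_M$ exceeds $3\eta_M$. Between $\sigma$ and $\sigma'$ there is then a zero of $\det(P_M-4\eta_M^2)$, formed with the polynomial data.

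This determinant is a polynomial in $(t,\sigma)$ of degree at most $M^C$, monic in $\sigma$. Apart from finitely many $t$, its real zeros with $|\sigma|\le CM$ lie on $M^C$ graphs of monotone functions: cut the irreducible components at their singular points, their horizontal and vertical tangents and the edges of the strip, and count with B\'ezout's theorem. By the weak maximal inequality, a monotone function of oscillation $CM$ is $S$-Lipschitz outside a set of measure $CM/S$. Lipschitz extension proves the claim.

For $t$ not yet excluded, failure of the conclusion forces $|s-\varphi|$ or $|s+\varphi-\varphi'|$ to be at most $3e^{-M^\eps}$. There are at most $M^CB^3\#\mathcal Z$ such functions, and each is monotone with slope at least $S$ in modulus.
\end{proof}

\section{Admissible families and the spatially constant solutions}
Let $\mathbf e_2,\mathbf e_3,\dots$ run periodically through the three coordinate vectors of $\R^3$. We let the mass vary as a complex variable $m'$ near $m$, only in order to differentiate with respect to it. All measure estimates are made at $m'=m$.

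\begin{defi}
An \emph{admissible family of order $n$} consists of $k_1,\dots,k_n\in\Z^3$, a compact set $\cC\subset\R^n$, a number $\rho\in(1,2]$, and towers $\omega_r\in\mathbb C^n$ and $U_r\in X_\rho$, with $U_r$ symmetric. The towers are in the variables $(m',\zeta)$, over the constant sequence $\{m\}\times\cC$. Put $V_r=m'+3U_r^2$, $\tm=\la V\ra$, $L=Q(p)+V$ and $\beta=\omega-K^T\mathbf e_{n+1}$. We require, uniformly on $\cC$:
\begin{enumerate}
\item[(A1)] $\|(Q(p_r)+m')U_r+U_r^3\|_\rho\le Ce^{-cr}$ on the complex domains.
\item[(A2)] $L$ has a right inverse on symmetric functions, with $\|L^{-1}f\|_{\rho'-s}\le\Gamma(1/s)\|f\|_{\rho'}$ for $1\le\rho'-s<\rho'\le\rho$.
\item[(A3)] $(\omega,V)$ satisfies $(\mathrm P_M)$ for all large $M$.
\item[(A4)] $\partial_\zeta\omega$ is invertible. If we write $d\tm=\chi\,dm'+b\cdot d\omega$, then
\[
\tm\ne0,\qquad \tm\ne\beta\cdot b,\qquad\chi\notin\mathcal F:=\{0,\tfrac12,\tfrac14,\tfrac16,\dots\}.
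\]
\end{enumerate}
\end{defi}
The operator $L$ is symmetric and its range contains all symmetric trigonometric polynomials. Hence it is injective on symmetric functions, and $L^{-1}$ is also a left inverse. Differentiating (A1) in the direction $dm'=1$, $d\omega=0$ gives
\begin{equation}\label{chi}
\chi=1-6\la U\,L^{-1}U\ra.
\end{equation}

\begin{prop}\label{base}
There is an open set $\mathcal O\subset(0,\infty)$ of full measure with the following property. The spatially constant solutions with energy in a given compact interval of $\mathcal O$ form an admissible family of order $1$, with $k_1=0$ and $\zeta=\omega$. Moreover $dE/d\omega\ne0$ and $\hat U(1)\ne0$.
\end{prop}
\begin{proof}
\textbf{Step 1: The explicit solutions and (A4).} Up to time translation, the solutions with $E>0$ are
\[
u=\sqrt{2h}\,\varpi\cn(\varpi t\,|\,h),\qquad m=\varpi^2(1-2h),\qquad E=(2\pi)^3\varpi^4h(1-h),\qquad \omega=\frac{\pi\varpi}{2\mathbf K},
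\]
where $h\in(0,1)$ is the squared modulus and $\mathbf K(h)$ is the complete elliptic integral. The profile $U$ is symmetric and analytic, and $\hat U(1)>0$. With $c=\la\cn^2\ra\in(0,1)$, Legendre's differentiation formulas read $\mathbf K'=c\mathbf K/(2-2h)$ and $(hc\mathbf K)'=\mathbf K/2$. We have $\tm=m+6\varpi^2hc$, and at fixed $\omega$,
\[
\partial_hm=\varpi^2\Big(\frac{c(1-2h)}{1-h}-2\Big)<0,\qquad\partial_h\tm=\varpi^2\Big(1+\frac{c(1-2h)+3hc^2}{1-h}\Big).
\]
So $(m,\omega)$ are analytic coordinates, as are $(m,E)$. This gives $dE/d\omega\ne0$, and (A1) with constant towers.

Homogeneity gives $2m\chi+\omega b=2\tm$, that is, $\beta b-\tm=\tm-2m\chi$. For $h\le1/2$ we have $m\ge0$, $\tm>0$ and $\chi<0$, so (A4) holds. The quantities $\chi$, $\tm/\varpi^2$ and $(\tm-2m\chi)/\varpi^2$ are analytic functions of $h$ alone. Hence (A4) fails only on a closed countable subset of $(0,1)$. If $m\ge0$ we can take $\mathcal O=(0,\infty)$. If $m<0$, then $h$ is strictly monotone in $E$, and only countably many energies are removed.

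\textbf{Step 2: (A2).} The even solutions of the linearized ordinary differential equation are the multiples of $\partial_Eu$. This function is not periodic, since $d\omega/dE\ne0$. Thus $L$ is injective on symmetric functions. It has compact resolvent in $X_1$ and in $X_2$, so (A2) follows from the Fredholm alternative and interpolation.

\textbf{Step 3: (A3).} A site with $|Q(\xi+p(\ell))|\ge2|\hat V|_1+1$ is $1$-regular, with $g$ a multiple of $\delta_0$. The number of other sites is bounded uniformly in $\xi$. Step 1 of Proposition \ref{step}, with these sites in place of the resonant ones, proves (i).

For (ii), let $D_k$ be the trace of the monodromy matrix of $w''+(|k|^2+V(\omega t))w=0$. In the variables $((1+|k|)w,w')$, the propagator over a period is bounded uniformly in $k$ and has determinant $1$. Solving with Floquet multiplier $e^{2\pi i\sigma/\omega}$ by variation of constants gives
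\[
\sv_M(\sigma,k)\ge C^{-1}|D_k-2\cos(2\pi\sigma/\omega)|.
\]
Together with \eqref{sing}, this bounds the measure in (ii) by $CM\sqrt{\eta_M}$.
\end{proof}

\section{Adding a frequency}
\begin{thm}\label{add}
Take an admissible family of order $n$ and $\delta>0$. For every large integer $\lambda$ and then every small $\bar a>0$, there is an admissible family of order $n+1$, with $k_{n+1}=\lambda\mathbf e_{n+1}$, on a compact set $\cC'\subset\cC\times[\bar a,2\bar a]$ of measure at least $\bar a(|\cC|-\delta)$. At $(\zeta,a)\in\cC'$ it has the form
\[
\omega'=(\omega(\zeta),\Omega),\qquad U'=U(\zeta)+aW,\qquad \hat W(0,1)=\tfrac12.
\]
The maps $\Omega$ and $W\in X_1$ are bounded and Lipschitz, uniformly in $\bar a$.
\end{thm}

By (A4), $\omega$ is locally bi-Lipschitz on $\cC$. After removing measure $\delta/4$ we may therefore assume
\begin{equation}\label{dioph}
|\beta\cdot\ell|\ge\gamma|\ell|^{-n-1}\qquad(\ell\ne0)
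\end{equation}
for some $\gamma>0$. Replacing $r$ by a multiple, we may also assume that the given towers converge at the rate $4^{-r}$. Constants are independent of $\lambda$ and $a$ unless we say otherwise.

\subsection{Step 1: The iteration}
Write $(\theta,\varphi)\in\T^n\times\T$, $z=(\ell,j)\in\Z^n\times\Z$, and $\Omega=\sqrt{\lambda^2+\kappa}$. Then $p'(z)=(\omega\cdot\ell+j\Omega,K\ell+jk_{n+1})$, and the new symbol is
\begin{equation}\label{q}
q(z)=Q(p'(z))=Q(p(\ell))-\kappa j^2-2j\lambda\,\beta\cdot\ell-2j(\Omega-\lambda)\,\omega\cdot\ell.
\end{equation}
Call $z$ \emph{mixed} if $\ell\ne0$ and $j\ne0$. Let $J$ be the multiplier equal to $0$ at $(0,\pm1)$, to $1/\lambda$ at mixed sites, and to $1$ elsewhere. The unknown is a symmetric function $v$, and we set
\[
\kappa=\hat v(0,1),\qquad W=\cos\varphi+Jv,\qquad \Phi(v)=(q+V)W+3aUW^2+a^2W^3.
\]
The function $U+aW$ is a solution when $\Phi(v)=0$. Let $\Phi_r$ be the same map formed with $\omega_r,U_r,V_r$.

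Fix $\rho_\infty\in(1,\rho)$ and put $\rho_r=\rho_\infty+4/r$. Let $\mathcal X_r$ be the space of symmetric trigonometric polynomials of degree at most $r^8$, normed by $\|\cdot\|_{\rho_r}$. Let $\Pi_r$ be the truncation to $|z|\le r^4$. The factor $J$ cancels the factor $\lambda$ in \eqref{q}. So, on bounded subsets of $\mathcal X_r$, the map $\Phi$ and its first two derivatives in $(v,\omega,U,V,a)$ are $O(r^{16})$.

We now choose $\Gamma_1$, $\Gamma_2\ge(r\Gamma_1)^{100}$, a large $r_0$, a small $a_0$ and a large $\lambda$, in this order. The function $\Gamma_1$ is specified after Lemma \ref{param}. We define $v_r\in\mathcal X_r$ on the complex $a_0/\Gamma_2(r)$-neighbourhood of a compact set $\cC_r$ of points $(m,\zeta,a)$, so that
\begin{equation}\label{ind}
\|\Phi_r(v_r)\|_{\rho_r}\le2^{-r},\qquad\|v_{r+1}-v_r\|_{\rho_r}\le\Gamma_1(r)2^{-r}.
\end{equation}
We omit the entry $m$ from real points. Start with $\cC_{r_0}=\cC\times[-a_0,a_0]$ and
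\[
\hat v_{r_0}(0,\pm1)=\la V_{r_0}\ra,\qquad \hat v_{r_0}(\ell,\pm1)=\pm\frac{\hat V_{r_0}(\ell)}{4\beta_{r_0}\cdot\ell}\quad(0<|\ell|\le r_0^8),
\]
the other coefficients being zero. By \eqref{dioph}, $\|v_{r_0}\|_{\rho_{r_0}}$ is bounded independently of $r_0$. The residual is $O(e^{-cr_0^4})+O_{r_0}(\lambda^{-1}+a_0)\le2^{-r_0}$.

Let $\mathcal A_r=\partial_v\Phi_r(v_r):\mathcal X_r\to X_{\rho_r}$. Transposes refer to the bilinear extension of the real scalar product. Define
\begin{gather*}
G_r=(\mathcal A_r^T\mathcal A_r+\Gamma_1(r)^{-2})^{-1}\mathcal A_r^T,\qquad v_{r+1}=v_r-G_r\Pi_r\Phi_r(v_r),\\
\cC_{r+1}=\{(\zeta,a)\in\cC_r:\ \|(\mathcal A_rG_r-I)\Pi_r\|\le1/5\text{ on symmetric functions}\}.
\end{gather*}
At real points $\|G_r\|\le\Gamma_1(r)/2$. Consider the ball of radius $a_0/\Gamma_2(r+1)$ about a point of $\cC_{r+1}$. By the Schwarz lemma, $v_{i+1}-v_i$ varies there by at most $2\Gamma_1(i)2^{-i}\Gamma_2(i+1)/\Gamma_2(r+1)$ for $i<r$. With our choice of $r_0$ and $a_0$, all the arguments of $\mathcal A_r$ therefore vary by $O(1/\Gamma_2(r))$. By a Neumann series, $G_r$ is holomorphic on the ball, with $\|G_r\|\le\Gamma_1(r)$ and $\|(\mathcal A_rG_r-I)\Pi_r\|\le1/4$. Since $(\rho_r-\rho_{r+1})r^2\ge2$,
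\[
\|\Phi_{r+1}(v_{r+1})\|_{\rho_{r+1}}\le(e^{-2}+\tfrac14)2^{-r}+Cr^{16}\Gamma_1(r)^24^{-r}\le2^{-r-1}.
\]
This proves \eqref{ind}. Thus $v_r$ is a tower in $X_{\rho_\infty}$, uniformly in $\lambda$. The maps $\omega'_r=(\omega_r,\Omega_r)$ and $U'_r=U_r+aW_r$ are towers satisfying (A1).

Multiplication of $\hat v(\ell,j)$ by $(-1)^{j+1}$, combined with $a\mapsto-a$, commutes with the whole construction. Hence $\kappa_r$ and $\tm'_r=m'+3\la U_r'^2\ra$ are even in $a$.

\subsection{Step 2: Twist and transversality}
In this step $|a|\le1/\lambda$, $\log\lambda\le r\le\infty$ and $(\zeta,a)\in\cC_r$. The symbol $o(1)$ refers to $\lambda\to\infty$ and is uniform. We omit the index $r$.

\begin{lem}\label{twist}
We have $\kappa=\tm+o(1)$ and $\tm'=\tm+o(1)$, also after one derivative in $(m',\zeta)$. For $a\ne0$,
\[
\frac{\partial\kappa}{\partial(a^2)}=\frac32\chi-\frac34+o(1),\qquad\frac{\partial\tm'}{\partial(a^2)}=\frac32\chi+o(1).
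\]
For large $\lambda$, the new family satisfies {\rm(A4)} at the points of $\cC_\infty$ with $0<|a|\le1/\lambda$.
\end{lem}
\begin{proof}
The mixed part of $W$ is $O(1/\lambda)$, with its parameter derivatives. Write the rest as $w(\theta)+Z(\varphi)$. By symmetry $U$, $w$, $Z$ and $Z^3$ have mean zero. Project \eqref{ind} on $j=0$ and on $\ell=0$. Up to errors which are $o(1)$ with two parameter derivatives,
\begin{gather*}
Lw+3aU(w^2+\la Z^2\ra)+a^2(w^3+3w\la Z^2\ra)=0,\\
\big(\kappa\partial_\varphi^2+\tm+6a\la Uw\ra+3a^2\la w^2\ra\big)Z+a^2Z^3=0.
\end{gather*}
As $\hat Z(1)=1/2$, we get, up to such errors,
\begin{align*}
\kappa&=\tm+6a\la Uw\ra+3a^2\la w^2\ra+2a^2\widehat{Z^3}(1),\\
\tm'&=\tm+6a\la Uw\ra+3a^2\la w^2\ra+3a^2\la Z^2\ra.
\end{align*}
This proves the first assertion. Since $\tm\ne0$, the equation for $Z$ gives $Z=\cos\varphi+o(1)$. The equation for $w$ and (A2) give $w=o(1)$ and $\partial_aw=-\frac32L^{-1}U+o(1)$. By \eqref{chi},
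\[
\partial_a^2\kappa=3\chi-\tfrac32+o(1),\qquad\partial_a^2\tm'=3\chi+o(1).
\]
An even tower satisfies $\partial_af_r/a=\partial_a^2f_r+O(a)$. For $r\le(\log|a|)^2$ this is Taylor's formula, since the segment from $0$ to $a$ lies well inside the domain. The later terms of the tower change the derivatives by $O(a^2)$. The second assertion follows.

In particular $\partial_a\Omega\ne0$, so the block triangular matrix $\partial\omega'/\partial(\zeta,a)$ is invertible. Eliminating $d(a^2)$ gives, in the basis $(dm',d\omega,d\kappa)$,
\[
d\tm'=\frac{d\tm-2\chi\,d\kappa}{1-2\chi}+o(1).
\]
Thus $\chi'=\chi/(1-2\chi)+o(1)$. This map subtracts $2$ from $1/\chi$, so $\chi'$ stays outside the compact set $\mathcal F$. Also $b'_i=O(1)$ for $i\le n$, whereas $|b'_{n+1}|\ge c\lambda$ because $d\kappa=2\Omega\,d\Omega$. As $\mathbf e_{n+2}\perp k_{n+1}$, we have $\beta'_{n+1}=\Omega$. Hence $|\beta'\cdot b'|\ge c\lambda^2>|\tm'|$.
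\end{proof}

Put $s_z=\omega\cdot\ell+j\Omega$. Its first two $\zeta$-derivatives are $O(|\ell|+|j|/\lambda)$.

\begin{lem}\label{transv}
Let $\lambda$ be large and $z=(\ell,j)\in\R^{n+1}$. If $|q(z)|\le\lambda|\ell|^2$, or if $|q(z)|\le\lambda^{-2}|z|^2$, then
\[
|j|\le C\lambda|\ell|,\qquad|\nabla_\zeta s_z|\ge c|\ell|.
\]
\end{lem}
\begin{proof}
If $|j|>C\lambda|\ell|$, then \eqref{q} gives $|q|\ge|\tm|j^2/2$. This proves the first bound, and shows that the second hypothesis implies the first. At fixed $m'$ and $a$,
\[
ds_z=\Big(\ell+\frac j{2\Omega}b\Big)\cdot d\omega+o(|\ell|).
\]
This suffices when $|j|\le\sqrt\lambda|\ell|$. Otherwise, dividing \eqref{q} by $j$ gives $j/(2\Omega)=-\beta\cdot\ell/\tm+o(|\ell|)$. The map $\ell\mapsto\ell-(\beta\cdot\ell)b/\tm$ has determinant $1-\beta\cdot b/\tm$, which is nonzero by (A4).
\end{proof}

\subsection{Step 3: An approximate inverse}
For $r_0\le r\le\infty$ and $(\zeta,a)\in\cC_r$, define the \emph{test data} of index $r$ to be
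\[
(\omega,\Omega_r),\qquad V^*=m+3(U+aW_r)^2,
\]
where $\omega$ and $U$ are the limits of the old towers. In this step $q$ is formed with the test data, and
\[
\mathcal Ah=(q+V^*)Jh+\hat h(0,1)\,(\partial_\kappa q)W_r,\qquad\partial_\kappa q=-j^2-j\,\omega\cdot\ell/\Omega_r.
\]
For finite $r$ we have $\|\mathcal A-\mathcal A_r\|\le Cr^{16}4^{-r}$ on $\mathcal X_r$.

Put $T=\lambda^{1/(4n+8)}$, $\eps'=\eps_{n+1}$ and $\alpha'=\alpha_{n+1}$. From now on $M(\cdot)$ is the function \eqref{scale} with exponent $\eps'$. Consider the following condition.
\begin{itemize}
\item[$(\mathrm G_r)$] For $T\le|z|\le r^4$ there is a real $g_z$, supported within distance $M=M(|z|)$ of $z$, with $|g_z|_1\le e^{M^{1/4}}$ and $|(q+\hat V^**)g_z-\delta_z|_1\le2e^{-(\log|z|)^2}$.
\end{itemize}

\begin{lem}\label{param}
Suppose that $(\mathrm G_r)$ holds and that $|a|$ is small, depending on $\lambda$. For finite $r$ there is a real linear map $G$ from the symmetric trigonometric polynomials of degree at most $r^4$ to $\mathcal X_r$ such that
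\[
\|\mathcal AGf-f\|_{\rho'}\le\tfrac1{20}\|f\|_{\rho'},\qquad\|Gf\|_{\rho'}\le\Gamma_0(r)\|f\|_{\rho'}\qquad(1\le\rho'\le\rho_r).
\]
Here $\Gamma_0$ does not depend on $\Gamma_1,r_0,\lambda,a$. For $r=\infty$ the first bound holds for all degrees, and the second is replaced by $\|Gf\|_{\rho'}\le C_\lambda\|\Gamma(|z|)f\|_{\rho'}$.
\end{lem}
\begin{proof}
We split $f$ into five orthogonal parts according to the site $z$. Each relative error below is as small as we wish, when $r_0$, $\lambda$ and $1/|a|$ are taken large in this order.

\emph{Sites with $|z|<T$ and $j=0$.} Take $L^{-1}f$, truncated at degree $r^8$. With $s=r^{-2}$ we have $\|f\|_{\rho'+2s}\le e^2\|f\|_{\rho'}$, so (A2) gives $\|L^{-1}f\|_{\rho'+s}\le\Gamma(r)\|f\|_{\rho'}$. The truncation costs $\Gamma(r)e^{-r^2/2}$. Also $\|L^{-1}f\|_{\rho'}\le C_\lambda\|f\|_{\rho'}$, so $V^*-V$ costs $C_\lambda|a|$.

\emph{Mixed sites with $|z|<T$.} By \eqref{dioph} and \eqref{q}, $|q|\ge\gamma\lambda|\ell|^{-n-1}\ge\sqrt\lambda$. Take $Gf=\lambda q^{-1}f$. Its relative norm is at most $\gamma^{-1}r^{4n+4}$, and the error $V^*q^{-1}f$ has relative size $O(\lambda^{-1/2})$.

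\emph{Sites $(0,j)$ with $3\le|j|<T$.} By \eqref{ind}, $\kappa_r$ is close to $\tm$, so $|\tm-\kappa_rj^2|\ge|\tm|$. For $g=(\tm-\kappa_rj^2)^{-1}f$ we have $(q+V)g=f+(V-\tm)g$. The last term lives on mixed sites. Remove its part with $|\ell|<\min(T,r^4)$ by the previous case. What remains is small, because $V\in X_\rho$ and $V^*-V=O(a)$.

\emph{Sites $(0,\pm1)$.} By \eqref{ind},
\[
\|(\partial_\kappa q)W_r+\cos\varphi\|_{\rho'}\le C_{r_0}\lambda^{-1}+C\sum_{i\ge r_0}i^{16}\Gamma_1(i)2^{-i}.
\]
Take $Gf=-2f$.

\emph{Sites with $|z|\ge T$.} Within distance $|z|^{1/2}$ of $z$, the weight of $X_{\rho'}$ varies by a bounded factor. Farther away, only $\hat V^**g_z$ contributes to the error, and \eqref{concave} gains a factor $e^{-c|z|^{1/4}}$. Hence the error of $g_z$ has $X_{\rho'}$ norm at most $|z|^{-n-2}e^{\rho'|z|^{1/2}}$. Let $g$ be the symmetric part of the function with coefficients $\sum_z\hat f(z)g_z$. It vanishes at $(0,\pm1)$, so we can take $Gf=J^{-1}g$. The projection on symmetric functions commutes with $q+V^*$, so the relative error is $O(1/T)$. Finally $\lambda e^{M(|z|)^{1/4}}\le\Gamma(|z|)$, because $\lambda\le|z|^{4n+8}$. The Cauchy--Schwarz inequality gives the bound on $G$.
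\end{proof}

Choose $\Gamma_1\ge10\Gamma_0$. At a real point, $G_rf$ minimizes $\|\mathcal A_rh-f\|^2+\Gamma_1(r)^{-2}\|h\|^2$ over $h\in\mathcal X_r$. The choice $h=Gf$ makes this at most $\|f\|^2/50$. Therefore, for small $|a|$,
\begin{equation}\label{survive}
(\zeta,a)\in\cC_r\ \text{ and }\ (\mathrm G_r)\quad\Longrightarrow\quad(\zeta,a)\in\cC_{r+1}.
\end{equation}

\subsection{Step 4: The excluded parameters}
Fix $|a|\le1/\lambda$; all measures in this step are in $\zeta$. Put $N_M=\exp(M^{\eps'/2})$. For large $M$, the equality $M(N)=M$ implies $N_M/2\le N\le N_M$. Moreover $\Gamma(M)=N_M^{o(1)}$, and $e^{-M^{\eps'}}$ is smaller than every negative power of $N_M$.

Cover $\{\zeta:(\zeta,a)\in\cC_M\}$ by at most $\Gamma(M)$ cubes of side $1/\Gamma(M)$, on which the $M$th terms of the towers satisfy the hypotheses of Lemma \ref{elim}. We call them $M$-cubes. Test data of any index $r\ge M$ are $O(e^{-cM})$-close to these terms, so they can serve as starred data, as can the old limit data. This error is also negligible in $q(z)$ and $s_z$ for $|z|\le N_M^C$. Whenever Lemma \ref{transv} applies at one point of an $M$-cube, the bound on the second derivatives shows that one partial derivative of $s_z$ is at least $c|\ell|$ in modulus on the whole cube.

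The first lemma compares the new lattice with the old operator, uniformly in $\lambda$.

\begin{lem}\label{bridge}
There is a set of $\zeta$, whose measure tends to $0$ as $\lambda\to\infty$ uniformly in $a$, outside which the following holds. If $(\zeta,a)\in\cC_r$ and $T\le|z|\le r^4$, then $p'(z)$, formed with the test data, is not $M(|z|)$-resonant for the old data $(\omega,V)$ on $\Z^n$.
\end{lem}
\begin{proof}
Suppose it is, and let $M=M(|z|)\le r$. By \eqref{sing}, $|q(\ell',j)|\le C$ for some $\ell'$ with $|\ell'-\ell|\le M$. We have $\ell'\ne0$, since otherwise $|z|\le M+C$. So Lemma \ref{transv} applies to $z'=(\ell',j)$.

Suppose that $|\ell'|\ge T/2$. From $|z|\le C\lambda|\ell'|+M$ we get $|\ell'|\ge c|z|^{1/(4n+9)}$. Since $\nabla s_z-\nabla s_{z'}=O(M)$, one partial derivative of $s_z$ exceeds $3S$ in modulus on the $M$-cube, where $S=N_M^{1/(4n+10)}$. On each $M$-cube apply Lemma \ref{elim} to the old data, which satisfy $(\mathrm P_M)$ by (A3). Take for $\mathcal Z$ all pairs $(s_z,K\ell+jk_{n+1})$ with $|z|\le N_M$ that have this property. The total measure removed is at most
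\[
\sum_{M\ge M(T)}\Gamma(M)\big(N_M^{-1/(4n+10)}+N_M^Ce^{-M^{\eps'}}\big)\longrightarrow0.
\]

Suppose that $|\ell'|<T/2$. Then $|z|\le\lambda^2$ and $|\ell|<T$, so $j\ne0$ and $|K\ell'+jk_{n+1}|\ge\lambda|j|/2$. Thus $s_{z'}$ is within $C/(\lambda|j|)$ of one of the constants $\pm|K\ell'+jk_{n+1}|$. Use the $M_*$-cubes, where $M_*=M(\lambda^2)\le r$, and the lower bound on a partial derivative of $s_{z'}$. Summing over $z'$, the measure is at most $C\Gamma(M_*)T^n\lambda^{-1}\log\lambda\to0$.
\end{proof}

Fix $\lambda$ so large that the preceding statements hold and that this set has measure less than $\delta/4$. Constants may now depend on $\lambda$, but still not on $a$. The next two lemmas concern the test data on $\Z^{n+1}$, with the exponents of order $n+1$.

\begin{lem}\label{far}
For large $M$ there is a set $\mathcal B_M$ of measure at most $N_M^{-\eps'/2}$ with the following property. Let $\zeta\notin\mathcal B_M$, $(\zeta,a)\in\cC_r$, $r\ge M$ and $M(N)=M$. Then the test data satisfy $(\mathrm D_N)$. If they satisfy $(\mathrm P_M)$, they also satisfy $(\mathrm R_N)$.
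\end{lem}
\begin{proof}
If $z$ violates $(\mathrm R_N)$, then \eqref{sing} gives $|q(z)|\le CN^{12\eps'}|z|\le\lambda^{-2}|z|^2$. By Lemma \ref{transv}, one partial derivative of $s_z$ is at least $c|z|\ge cN^{20\eps'}$ in modulus on the $M$-cube. Lemma \ref{elim}, with $S=N_M^{\eps'}$ and $B=N_M$, removes measure at most $\Gamma(M)N_M^{-\eps'}$.

Next let $z_1,\dots,z_d$ and $Y$ be as in $(\mathrm D_N)$. Their Gram matrix is $\mathsf A-ww^T$, where $w_i=s_{z_i}$ and $\mathsf A$ is the integer Gram matrix of their spatial frequencies. There are two cases.

If $\mathsf A$ has rank $d-1$, its adjugate is a positive integer multiple of $\mathsf v\mathsf v^T$, with $\mathsf v$ a primitive integer vector in its kernel. Put $z_*=\sum\mathsf v_iz_i\ne0$ and $f=s_{z_*}$. The determinant has modulus at least $f^2$, and $q(z_*)=-f^2$.

If $\mathsf A$ is invertible, put $f=1-w^T\mathsf A^{-1}w$. The determinant has modulus at least $|f|$. At the point under consideration put $z_*=\sum(\mathsf A^{-1}w)_iz_i$. Holding $z_*$ fixed, we have there
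\[
s_{z_*}=1-f,\qquad q(z_*)=f(1-f),\qquad\nabla f=-2\nabla s_{z_*}.
\]

In both cases, a violation implies $|f|\le2Y^{-20(n+1)}$ for the $M$th terms of the towers. Then $|z_*|\ge c$, and Lemma \ref{transv} gives $|\nabla f|\ge c$. Also $|\nabla^2f|\le CY^8$. Cut the $M$-cubes into cubes of side at most $Y^{-9}$; on each of them the violation has measure $O(Y^{-20(n+1)})$. There are $O(Y^{4(n+1)})$ choices of vectors. The total is at most
\[
\Gamma(M)\sum_{Y\ge(N_M/2)^{\eps'}}Y^{9n+4(n+1)-20(n+1)}\le\Gamma(M)N_M^{-\eps'}.\qedhere
\]
\end{proof}

\begin{lem}\label{transfer}
Let $M$ be large. If $|a|$ is small enough, depending on $M$, all test data satisfy $(\mathrm P_M)$.
\end{lem}
\begin{proof}
Up to convolution by $\hat V^*-\hat V=O(a)$, the new operator at $\xi$ is the direct sum over $j$ of the old operators at $\xi+p'(0,j)$. Since $\alpha'<\alpha_n$, a point which is resonant for the old operator is resonant for the new one. Since $\eps'<\eps_n$, a point which is good for the old operator is good for the new one. So (A3) gives (i).

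For (ii) let $M''=\lfloor M^{\alpha'}\rfloor$. Exclude the $\sigma$ for which some $\xi+p'(z)$, $|z|\le M$, is $M''$-resonant for the old operator. By (A3) their measure is at most $CM^{n+1}e^{-(M'')^{\eps_n}}\le e^{-M^{\eps'}}$. For the other $\sigma$, \eqref{apriori} bounds the new $\sv_M$ from below by
\[
cM^{-n-1}e^{-(M'')^{1/4}}-C|a|>3e^{-M^{\alpha'}}.\qedhere
\]
\end{proof}

\subsection{Step 5: Proof of Theorem \ref{add}}
Choose a large $M_1$ with $\sum_{M\ge M_1}N_M^{-\eps'/2}<\delta/4$. Choose $N_1\ge T$ so that, for $N\ge N_1$, Proposition \ref{step} applies in dimension $n+1$ and $M_1\le M\le M'<N$. Then take $\bar a$ small and $a\in[\bar a,2\bar a]$. In particular, Lemma \ref{transfer} is to hold for $M_1\le M\le N_1$. Let $\zeta$ lie outside $\bigcup_{M\ge M_1}\mathcal B_M$ and outside the set of Lemma \ref{bridge}.

Suppose that $(\zeta,a)\in\cC_r$. By induction on $N$, Lemma \ref{far} and Proposition \ref{step} give $(\mathrm P_N)$ and $(\mathrm R_N)$ for the test data, for $N_1\le N\le r^4$. Taking $N=|z|$, we obtain the functions $g_z$ of $(\mathrm G_r)$ for $|z|\ge N_1$. For $T\le|z|<N_1$, Lemma \ref{bridge} and (A3) give $g_z$ for the operator $q+V$. Passing to $V^*$ adds an error $C_{N_1}|a|$, which is acceptable for small $\bar a$. So $(\mathrm G_r)$ holds, and $(\zeta,a)\in\cC_{r+1}$ by \eqref{survive}.

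Hence $(\zeta,a)\in\cC_\infty$. The same argument with $r=\infty$ gives $(\mathrm G_\infty)$, and $(\mathrm P_M)$ for all $M\ge M_1$. The points of $\cC_\infty$ with these two properties form a Borel set. By Fubini's theorem it contains a compact set $\cC'$ of the required measure.

On $\cC'$ we have proved (A1), (A3) and (A4). For (A2), Lemma \ref{param} shows that $G(\mathcal AG)^{-1}$ is a right inverse of $\mathcal A$. Its norm from $X_{\rho'}$ to $X_{\rho'-s}$ is at most $C_\lambda\sup_t\Gamma(t)e^{-s\sqrt t}\le\Gamma(1/s)$. Let $L'=q+V^*$. Differentiating (A1) in $a$ gives $L'\partial_aU'+a(\partial_a\kappa)(\partial_\kappa q)W=0$. Therefore
\[
\mathcal Ah=L'\Big(Jh-\frac{\hat h(0,1)}{a\,\partial_a\kappa}\,\partial_aU'\Big).
\]
By Lemma \ref{twist} the denominator is bounded away from zero on $\cC'$. This proves (A2), with $\rho_\infty$ in place of $\rho$. The uniform bounds on $\Omega$ and $W$ hold because the towers of Step 1 do not depend on $\bar a$.\qed

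\section{The invariant measure and its estimates}
\begin{thm}\label{tori}
There are a Borel set $\mathcal E\subset(0,\infty)$ of full measure and a Borel map $(e,\theta)\mapsto\Psi^e(\theta)$ on $\mathcal E\times\T^\N$ such that each $\Psi^e$ is a KG torus of energy $e$. For every $s$, the distance in $\cH^{s,s-1}$ from $\Psi^e(\theta)$ to the spatially constant states is bounded uniformly in $e$ and $\theta$.
\end{thm}
\begin{proof}
\textbf{Step 1: Passage to the limit.} Fix a compact interval $[e_-,e_+]\subset\mathcal O$, a small $\delta>0$ and $s_0\ge1$. Let $I$ be the corresponding interval of frequencies $\omega_1$. Start from Proposition \ref{base} and apply Theorem \ref{add} repeatedly, with distinct primes $\lambda_n$ and amplitudes $a_n=\bar a_nt_n$, $t_n\in[1,2]$. Let $U^{(n)}$ be the profile of order $n$, and put
\[
\Psi_n(\theta)=\big[U^{(n)}(\theta+K^Tx),\ (\omega\cdot\partial_\theta U^{(n)})(\theta+K^Tx)\big].
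\]
A step does not change the earlier frequencies. So $\Psi_{n+1}-\Psi_n$ is $a_{n+1}$ times a map which is bounded and Lipschitz in the parameters, uniformly in $\bar a_{n+1}$. We choose the losses of measure, and each $\bar a_{n+1}$ after $\lambda_{n+1}$, so small that:
\begin{itemize}
\item the step loses measure at most $\delta2^{-n}$ in the variables $(\omega_1,t_2,\dots,t_{n+1})$;
\item in $C^1(\T^{n+1};\cH^{s_0+n,s_0+n-1})$, the norm of $\Psi_{n+1}-\Psi_n$ and its Lipschitz constant in $\omega_1$ are at most $\delta2^{-n}$;
\item for $j\le n$, the coefficient of $e^{i\theta_j}$ in the profile changes by at most $2^{-n-1}$ times its modulus at order $j$.
\end{itemize}
The parameters surviving every step form a compact subset of $I\times[1,2]^\N$, of product measure at least $|I|-\delta$. Each frequency map is locally bi-Lipschitz, so the frequencies are rationally independent almost everywhere on this set. By Fubini's theorem we can fix $(t_n)$ and a compact set $I'\subset I$, with $|I\setminus I'|\le2\delta$, on which all steps succeed and the frequencies are independent. For $\omega_1\in I'$, the limit $\Psi=\lim\Psi_n$ is a KG torus, by continuity of the flow. It depends continuously on $\omega_1$.

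\textbf{Step 2: The energies.} The function $E(\Psi)-E(\Psi_1)$ of $\omega_1\in I'$ has size and Lipschitz constant $O(\delta)$. Extend it to $I$ with the same bounds. The map $\omega_1\mapsto E(\Psi_1)$ is a diffeomorphism onto $[e_-,e_+]$. Hence the extended energy is bi-Lipschitz, and its image contains $[e_-+C\delta,e_+-C\delta]$. So the tori with $\omega_1\in I'$ are parametrized continuously by their energy, and these energies cover $[e_-,e_+]$ up to measure $C\delta$.

Make countably many such constructions, with intervals covering $\mathcal O$ and with $\delta\to0$ for each interval. In the $i$th construction take $s_0=i$. To each energy assign the torus from the first construction that reaches it. This defines $\mathcal E$ and $\Psi^e$. For given $s$, the difference $\Psi-\Psi_1$ is bounded in $\cH^{s,s-1}$ in each construction, and it is at most $1$ in all but finitely many of them.
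\end{proof}

Let $\mu_e$ be the image of the Haar measure under $\Psi^e$. Since $\nu(\mathcal E)=1$, we can set
\[
\mu=\int_{\mathcal E}\mu_e\,\nu(de).
\]
By Proposition \ref{erg}, $\mu$ is invariant, $\mu(\cH^\infty)=1$, the law of $E$ is $\nu$, and the last assertion of Theorem \ref{main} holds. So does Corollary \ref{cor}. Theorem \ref{tori} gives $\|y\|_{s,s-1}\le C_s(1+\|y\|_{1,0})$ almost surely. For every real $m$ we have $\|y\|_{1,0}^2\le C(1+E(y))$ when $E(y)>0$. This proves \eqref{bound}.

\section{Qualitative properties of the measure}
The next proposition, integrated in $e$, completes the proof of Theorem \ref{main}.

\begin{prop}
Let $e\in\mathcal E$. The measure $\mu_e$ vanishes on every subset of $\cH^{1,0}$ of finite Hausdorff dimension. No point of the torus $\Psi^e$ is invariant under a nonzero translation of $\T^3$.
\end{prop}
\begin{proof}
Let $\mathcal S$ have dimension less than $n$. After enlarging it, we may assume that it is Borel and has zero $n$-dimensional Hausdorff measure. Fix $(\theta_j)_{j>n}$. By Proposition \ref{erg}, the map $(\theta_1,\dots,\theta_n)\mapsto\Psi^e(\theta)$ is an injective $C^1$ immersion of $\T^n$, hence bi-Lipschitz. The preimage of $\mathcal S$ is therefore Lebesgue null. Fubini's theorem gives $\mu_e(\mathcal S)=0$.

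Translation by $x_0$ sends $\Psi^e(\theta)$ to $\Psi^e((\theta_j+k_j\cdot x_0)_j)$. If it fixes a point, injectivity gives $\lambda_j\mathbf e_j\cdot x_0\in2\pi\Z$ for all $j\ge2$. Each coordinate vector occurs with two distinct primes, so $x_0=0$ in $\T^3$.
\end{proof}

\end{document}
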